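\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\Gamma}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Linearity of two-strand surface braid groups]{On the linearity of two-strand surface braid groups and of Atiyah--Kodaira groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the braid group on two strands of a compact orientable surface of arbitrary genus is linear. For closed surfaces of genus at least two, the same holds for the quotients of the pure braid group by powers of the meridian of the diagonal. As a corollary, the fundamental groups of the Atiyah--Kodaira surfaces are linear. We also obtain the linearity of the partial pure braid groups of all triangle-free graphs, in positive genus. The representations are twisted homology groups of the twice punctured surface. We show that the growth of their second exterior powers computes a distance in a polygonal complex on which the braid group acts.
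\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}
\label{sec:intro}

Let $\Sigma_g$ be a compact Riemann surface of genus $g$, and let $\G$ be a finite simple graph with vertex set $\mathsf V$. Removing from $\Sigma_g^{\mathsf V}$ the diagonals indexed by the edges gives a quasi-projective manifold $F(g,\G)$. Its fundamental group $P(g,\G)$ is a \emph{partial pure braid group}; the complete graph on $n$ vertices gives the usual pure braid group $P_n(\Sigma_g)$. Berceanu, M\u acinic, Papadima and Popescu \cite{BMPP} computed the Malcev Lie algebras of these groups, and the germs at the origin of their $\SL_2(\C)$--representation varieties. They found that the non-abelian part of such a germ is pulled back from curves. When $g\ge2$ these curves are the factors of the product, so the representations in question do not notice that the diagonals were removed. We are concerned here with the opposite extreme: can one finite-dimensional representation see the whole group? Call a group \emph{linear} if it embeds in some $\GL_N(\C)$.

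The braid groups of the disc are linear, by the theorem of Bigelow \cite{Bi} and Krammer \cite{Kr}. Linearity for the sphere and the projective plane was deduced from it in \cite{BB, Ko, Ba}, and Soroko \cite{So} treated some small cases in genus one. In higher genus there are homological representations over non-commutative rings, due to An--Ko \cite{AK} and Blanchet--Palmer--Shaukat \cite{BPS}. To our knowledge, however, no braid group on two or more strands of a surface of genus $g\geq2$ was known to be linear. These groups are subgroups of mapping class groups, whose linearity is open from genus three on; see \cite{Br} for the present state of that problem. Our first main result settles the case of two strands, in every genus.

\begin{theorem}
\label{thm:main1}
The braid group on two strands of a compact orientable surface is linear. For $g\ge2$, a subgroup of index $2^{2g}$ of $P_2(\Sigma_g)$ embeds in $\GL_{8g}(\C)/\{\pm1\}$.
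\end{theorem}

The proof also applies to fundamental groups of projective surfaces. Let $C\in P_2(\Sigma_g)$ be a meridian of the diagonal. Denote by $G_k$ the quotient of $P_2(\Sigma_g)$ by the normal closure of $C^k$, and set $G_\infty=P_2(\Sigma_g)$.

\begin{theorem}
\label{thm:main2}
For $g\ge2$ and $2\le k\le\infty$, the group $G_k$ is linear. Consequently, if $X\to\Sigma_g\times\Sigma_g$ is a finite cover, branched exactly along the diagonal and with the same ramification index along all components above it, then $\pi_1(X)$ is linear.
\end{theorem}

Such covers include the surface bundles with non-zero signature of Atiyah \cite{At}, Kodaira \cite{Kod} and Hirzebruch \cite{Hi}, and the double Kodaira fibrations of Causin--Polizzi \cite{CP}. We are not aware of an earlier example of a Kodaira fibration whose fundamental group was known to be linear. The usual route, through virtual embeddings in right-angled Artin groups or Coxeter groups, is closed for these groups by a theorem of Py \cite{Py}.

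Returning to partial configuration spaces, we obtain the following. The embedding is an analog of the one found by Cohen and Falk \cite{CF} for graphic arrangements.

\begin{theorem}
\label{thm:main3}
Let $g\geq1$, and assume that $\G$ contains no triangle. Then $P(g,\G)$ embeds in a finite product of copies of $\pi_1(\Sigma_g)$ and $P_2(\Sigma_g)$. In particular, it is linear.
\end{theorem}

Our representations are of a familiar kind. We let braids act on the first homology of the twice punctured surface, with coefficients in a general local system having a fixed scalar monodromy at the two punctures. This is a form of the Long--Moody construction \cite{Lo}, or of Katz's convolution \cite{Ka}. To prove faithfulness we bend the local system along curves, as in \cite{JM}, and follow leading terms in the bending parameter, as Shalen \cite{Sh} does for amalgams. The picture of a leaf space mapping to a building, which guides the argument, comes from \cite{GMN, KNPS}.

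Two difficulties have to be overcome. First, leading terms may cancel when the two points separate and follow different routes of equal length. We avoid this by passing to the second exterior power, where the leading term of each step has rank one. Secondly, the resulting product of rank one matrices is non-zero only if infinitely many local determinants are non-zero, and on a closed surface these involve arbitrary braids in subsurfaces. We reduce them to determinants in a disc by applying the same growth estimate to finer and finer decompositions.

Section \ref{sec:straight} puts braids in normal form. Section \ref{sec:growth} contains the growth estimate, and Section \ref{sec:amp} treats the local determinants. The three theorems are proved in Section \ref{sec:faithful}. We do not settle the case of three or more strands. The computation in the disc (Lemma \ref{lem:disc}) uses in an essential way that there are only two points.

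\section{Decompositions and straightened braids}
\label{sec:straight}

Fix $k$ with $2\le k\le\infty$. For an oriented surface $S$, let $F(S)$ be the space of ordered pairs $(x,y)$ of distinct points of $S$; if $S$ is disconnected, we work in one component of this space. A \emph{braid} is a path in $F(S)$. Let $\widetilde F(S)$ be the covering of $F(S)$ defined by the normal closure of the $k$-th powers of the meridians of the diagonal. It is the universal covering when $k=\infty$. Two braids are \emph{equivalent} if they have lifts to $\widetilde F(S)$ with the same endpoints.

A \emph{decomposition} of $S$ is a map $\phi\colon S\to\cG$ onto a metric graph with finitely many edges, some of which may be rays, with the following properties. The preimage of a vertex is a compact connected subsurface with non-empty boundary. Over an open edge $e$, the map $\phi$ is a projection $c\times e\to e$, where $c$ is a circle or a closed interval. The edge is then called \emph{circular} or \emph{rectangular}, and the fibers over it are called \emph{leaves}.

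The preimage $Q(q)$ of a small ball around $q\in\cG$ is a \emph{piece}. It consists of its \emph{core} $\phi^{-1}(q)$ and of one \emph{port}, circular or rectangular, for each direction at $q$. If $q$ is not a vertex, the piece is called \emph{straight}; its core is a leaf and it has two ports. For $q=(q_1,q_2)\in\cG^2$, we put $Q(q)=Q(q_1)\cup Q(q_2)$. This is either one piece or a disjoint union of two pieces, each containing one of the points $x,y$.

Let $Q$ be such a union. For $x\in Q$, let $d(x)$ be the distance, measured in $\cG$, from $x$ to the core. We define two kinds of \emph{states}.
\begin{itemize}
\item A \emph{single state} is a component of the preimage in $\widetilde F(Q)$ of the set $\{d(x)\ne d(y)\}$. The point farther from the core is called \emph{active}.
\item A \emph{double state} is a component of the preimage of the set $\{d(x)>0,\ d(y)>0\}$. Both points are called active.
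\end{itemize}
Each active point of a state lies in a well-defined port. Let $\Lambda(Q)$ be the bipartite graph whose vertices are the states, with one edge for each component of the intersection of a single state with a double state. A \emph{transition} is an ordered pair of states $(\nu,\nu')$. It is realized by a braid in $Q$ leading from $\nu$ to $\nu'$. We call it \emph{taut} if the distance from $\nu$ to $\nu'$ in $\Lambda(Q)$ is at least $4$.

Now we attach a polygonal complex to a decomposition. Cut the rays of $\cG$ into unit intervals, cut $\cG^2$ into products of cells, and cut each square $e\times e$ along its diagonal. For $q\in\cG^2$, let $Y_q$ be the set of components of the preimage in $\widetilde F(S)$ of a small ball around $q$. These sets are locally constant along each open cell, and an element over a cell determines an element over each of its faces. They are therefore the fibers of a connected polygonal complex $Y\to\cG^2$, whose cells map homeomorphically onto cells. We give $Y$ the piecewise Euclidean metric pulled back from $\cG^2$.

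By construction, the link of a point of $Y$ above $q$ is a quotient of $\Lambda(Q(q))$, with edges of length $\pi/4$. Single states give the directions in which only one point moves. Double states give those in which the two points move with equal speed.

The complex $Y$ has finitely many isometry types of cells. By Bridson's theorem \cite[I.7.16, I.7.19, I.7.29]{BH}, any two of its points are joined by a shortest path made of finitely many segments, and at each break point the incoming and outgoing directions are at distance at least $\pi$ in the link. We arrange that the interior of each segment lies in an open cell.

Given a braid, let $\gamma$ be such a shortest path between the points of $Y$ defined by the ends of a lift. It gives an equivalent braid, which we call \emph{straightened}: it follows the segments of $\gamma$, and at each break point $q$ it performs a braid inside $Q(q)$. Let $a_j,b_j\ge0$ be the distances covered in $\cG$ by the two points along the $j$-th segment. Choose $\theta\in(0,1)$ different from all the ratios $\min(a_j,b_j)/\max(a_j,b_j)$. To each end of the $j$-th segment we attach a state of the corresponding $Q(q)$. It is the single state containing the braid near that end if the ratio is less than $\theta$, and the double state containing it otherwise.

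\begin{lemma}
\label{lem:taut}
At every break point of $\gamma$, the transition from the incoming to the outgoing state is taut.
\end{lemma}

\begin{proof}
Put $\vartheta=\arctan\theta$. The direction of a segment is at distance less than $\vartheta$ from its state if that state is single, and less than $\pi/4-\vartheta$ if it is double. Suppose that the transition is not taut. If the two states are of the same kind, they are at most two edges apart, and the angle at the break point is less than $\pi/2+2\cdot\pi/4$. If they are of different kinds, they are at most three edges apart, and the angle is less than $3\pi/4+\vartheta+(\pi/4-\vartheta)$. Both cases contradict the minimality of $\gamma$.
\end{proof}

\section{Twisted homology and its growth}
\label{sec:growth}

Put $\xi=e^{\pi i/k}$, with $\xi=1$ when $k=\infty$, and put $\zeta=-\xi$. Thus $\zeta$ is a root of unity different from $1$. Fix $r\ge4$ with $\zeta^{2r}=1$.

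Given a decomposition of $S$, choose one of the two sides of each rectangular edge, and let $\partial_-\subset\partial S$ be the union of the chosen sides. Let $P=\{x,y\}$, and let $\cL$ be a rank $r$ local system on $S\setminus P$ whose monodromy around each point of $P$ is the scalar $\zeta$. For a subsurface $B$, we write
\[
H(B)=H_1(B\setminus P,\ B\cap\partial_-\,;\ \cL).
\]
A braid transports both $\cL$ and $H(S)$, by an isotopy. The effect on $\cL$ is to tensor it with a rank one local system with values in $\langle\zeta\rangle$, since the holonomy of a loop is multiplied by $\zeta^{\pm1}$ whenever a point crosses it.

In a disc containing $P$, the half twist $\sigma$ acts on the homology relative to a boundary point through the Burau matrix, which has size $2$ and eigenvalues $1$ and $-\zeta=\xi$. For finite $k$ we get $\sigma^{2k}=1$. Hence equivalent braids induce the same map.

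\subsection*{Coefficient data}
A set of \emph{data} on a piece $Q$ consists of a rank $r$ complex local system $\cV$ on $Q$, together with an ordered basis $u^e_1,\dots,u^e_r$ of its stalk at each port $e$. At a circular port we require an eigenbasis for the holonomy, with distinct eigenvalues not in $\langle\zeta\rangle$. On a straight piece we require the bases at the two ports to be the same, in opposite orders. We write
\[
\psi^e_1=(u^e_r)^*,\qquad \psi^e_2=(u^e_{r-1})^*
\]
for the last two vectors of the dual basis. After trivializing one stalk, the data form an algebraic variety $\cR(Q)$. The local system used on $Q\setminus P$ is $\cL=\cV\otimes\chi$, where $\chi$ has rank one, takes values in $\langle\zeta\rangle$, and has monodromy $\zeta$ around the points of $P$. All assertions below are meant for every such $\chi$.

\begin{lemma}
\label{lem:irr}
The variety $\cR(Q)$ is irreducible if $Q$ is straight, or has at most one circular port and a boundary circle which is not a port, or is planar with at least three boundary circles.
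\end{lemma}

\begin{proof}
In the first two cases the holonomy at a circular port is a free parameter, and the claim is clear. In the last case $\cV$ is given by matrices with $M_1\cdots M_b=1$, any two of which are independent parameters. Consider the covering obtained by ordering the eigenvalues at the circular ports. Its monodromy group maps onto each of the symmetric groups involved. A small loop around a general point of the discriminant of $M_i$ gives a transposition in the $i$-th factor, and acts trivially in the others. So the monodromy is the full product, and the covering is connected.
\end{proof}

Only pieces covered by this lemma will occur. Data are \emph{very general} if they avoid a suitable countable union of proper subvarieties.

\subsection*{Amplitudes}
A leaf which misses $P$ is acyclic. For a circle this is the condition on the eigenvalues, and for an interval it holds because exactly one endpoint lies in $\partial_-$. By Mayer--Vietoris, cutting along leaves splits $H$ into a direct sum.

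Let $B$ be a \emph{strip}, that is, the region between two leaves in a port $e$, and suppose that it contains $j$ points of $P$. The basis $u^e_i$ splits $\cL$ on $B\setminus P$, and gives
\[
H(B)=H(B)_1\oplus\dots\oplus H(B)_r,\qquad \dim H(B)_i=j .
\]
Suppose that $j=1$. In a rectangular port, let $\alpha$ and $\beta$ be the arcs joining the point to the side in $\partial_-$ and to the opposite side. In a circular port, let both be arcs joining the point to the outer boundary circle of $B$. We turn these arcs into cycles by adding a multiple of a small circle around the point and, in the circular case, a multiple of the boundary circle. Then $H(B)_i$ is spanned by $\alpha\otimes u_i^e$. By Poincar\'e duality, the projection onto $H(B)_i$ is given by intersection with $\beta\otimes(u_i^e)^*$, up to a non-zero factor.

Each state has an \emph{incoming plane}, which is a subspace of $H(Q)$, and an \emph{outgoing plane}, which is a quotient of $H(Q)$. For a single state, take a strip $B$ containing only the active point. The incoming plane is $H(B)_1\oplus H(B)_2$, and the outgoing plane is $H(B)_r\oplus H(B)_{r-1}$. For a double state, take the strips containing the active points, using one strip if they lie in the same port. The incoming plane is the sum of their spaces $H(B)_1$, and the outgoing plane is the sum of their spaces $H(B)_r$. These planes are preserved by braids which stay in the state.

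The \emph{amplitude} of a transition $(\nu,\nu')$ is the determinant of the map, induced by transport, from the incoming plane of $\nu$ to the outgoing plane of $\nu'$. It is a regular function of the data, defined up to a unit. Since it is a determinant of intersection numbers of cycles coming from the ports, it does not depend on boundary conditions imposed elsewhere.

Suppose that the two points lie in different pieces. Then each point has its own set of single states, and a double state is a pair of these. A transition is taut in exactly two cases: both states are single, with the same active point, and they are distinct; or both are double, and the states of both points change. In the first case the amplitude is a $2\times2$ determinant computed in one piece. In the second it is a product of two factors, one from each piece.

Accordingly, we call a piece $Q$ \emph{good} if no taut transition has identically vanishing amplitude, both when the two points lie in $Q$, and when one lies in $Q$ and the other in an auxiliary straight rectangular piece. If all pieces of a decomposition are good, then very general data give non-zero amplitudes to all taut transitions, in all $Q(q)$.

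\subsection*{The growth estimate}
Let $\K$ be the field of fractions of the ring of finite sums $\sum c_st^s$, with $c_s\in\C$ and $s\in\mathbb R$. It carries the usual degree function. For $\theta\in(0,1)$, put
\[
(w_1,\dots,w_r)=(1,\theta,0,\dots,0,-\theta,-1).
\]
Suppose that data are given on the vertex pieces of a decomposition. We glue the local systems $\cV\otimes\chi\otimes\K$ along an edge of length $\ell$, with ports $e$ and $e'$, by the rule
\begin{equation}
\label{eq:glue}
u^{e'}_{r+1-i}=t^{w_i\ell}\,u^e_i .
\end{equation}
On a circular edge the eigenvalues must match. The result is a local system $\cL$ over $\K$. On the leaf at distance $s$ from the core in the direction $e$, we use the basis $t^{w_is}u_i^e$. This defines data on all straight pieces.

For a configuration $P$, cut $S$ into the vertex pieces, the pieces containing the points, and empty strips. Each summand of $H(S)$ is then a complex vector space tensored with $\K$. The \emph{degree} of a linear map between such spaces is the largest degree of its entries in complex bases. Finally, put
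\[
\|(a,b)\|=\max\{(1+\theta)|a|,\ (1+\theta)|b|,\ |a|+|b|\}.
\]

\begin{prop}
\label{prop:growth}
Assume that all taut transitions have non-zero amplitude. Let $T$ be the map on $H(S)$ induced by a braid, and let $a_j,b_j,\theta$ be as in Section \ref{sec:straight}. Then
\[
\deg {\textstyle\bigwedge^2}\,T=\sum_j\|(a_j,b_j)\| .
\]
\end{prop}

\begin{proof}
Using the straightened braid, we write $T=A_ND_N\cdots A_1D_1A_0$. Here $A_j$ comes from a braid inside one $Q(q)$, and so it is an invertible complex matrix. The factor $D_j$ comes from the $j$-th segment.

Along that segment each moving point stays in one edge. If both points are in the same edge, their order is constant, or else they stay on a common leaf. So the splitting of $H(S)$ by the strips around the moving points is preserved, and $D_j$ only records the change of bases. It is diagonal, with entries $t^{w_ia_j}$ and $t^{w_ib_j}$ on the strips, and $1$ elsewhere.

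Say that $a_j\ge b_j$. If $b_j<\theta a_j$, the two largest exponents are $a_j$ and $\theta a_j$. If $b_j>\theta a_j$, they are $a_j$ and $b_j$. In both cases all other exponents are strictly smaller than these two. Therefore $\bigwedge^2D_j$ has degree $\|(a_j,b_j)\|$, and its leading coefficient has rank one. This coefficient is the projection onto the determinant of the outgoing plane of the state at the start of the segment, followed by the inclusion of the determinant of the incoming plane of the state at its end.

The coefficient of $t^{\sum\|(a_j,b_j)\|}$ in $\bigwedge^2T$ is thus a rank one matrix, multiplied by the product of the amplitudes at the break points. It is non-zero by Lemma \ref{lem:taut}.
\end{proof}

\section{Non-vanishing of amplitudes}
\label{sec:amp}

Our goal in this section is Proposition \ref{prop:planar}. We begin with the only case which requires a computation.

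\begin{lemma}
\label{lem:disc}
A disc with at most three ports, all rectangular, is good. This includes the straight rectangular piece.
\end{lemma}

\begin{proof}
The system $\cV$ is trivial. Note that $\psi^e_i(u^e_j)=0$ for $i,j\le2$, because $r\ge4$. For general data, the following numbers are non-zero whenever $e,e',e''$ are distinct ports:
\begin{gather}
\psi_1^{e'}(u_1^e),\qquad (\psi^{e'}_1\wedge\psi^{e'}_2)(u_1^e\wedge u_2^e),\label{eq:g1}\\
(\psi_1^{e'}\wedge\psi_1^{e''})(u^e_1\wedge u^e_2),\qquad (\psi^e_1\wedge\psi^e_2)(u_1^{e'}\wedge u_1^{e''}).\label{eq:g2}
\end{gather}
On a straight piece, the numbers \eqref{eq:g1} are equal to $1$, and \eqref{eq:g2} does not occur.

Two arcs which end at the same point of $P$, and are otherwise disjoint, have non-zero intersection number with coefficients in $\chi$. Together with \eqref{eq:g1}, this settles the case of one point in the disc.

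Now let both points be in the disc. For a single state $\nu$, write $\alpha_\nu$ and $\beta_\nu$ for the arcs at its active point. The arcs joining a point of $P$ to a given boundary point form one free orbit $\{\alpha_m=\sigma^m\alpha_0\}$ of the half twist. The single states at a given port correspond to the classes of $m$ modulo $2k$ (to the integers $m$, if $k=\infty$), and the parity of $m$ tells which point is active.

Let $\beta$ be an arc joining a point of $P$ to another boundary point. Exactly one $\alpha_m$ is disjoint from $\beta$; say it is $\alpha_0$. Then $\alpha_1$ meets $\beta$ only at their common endpoint. Since $\sigma$ has eigenvalues $1$ and $\xi$,
\[
\langle\alpha_m,\beta\rangle=c\,\frac{\xi^m-1}{\xi-1},\qquad c\ne0,
\]
where the fraction is read as $m$ if $\xi=1$. This vanishes exactly when $\alpha_m$ and $\alpha_0$ define the same state. We record the consequences, which remain true with $\alpha$ and $\beta$ interchanged.
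\begin{enumerate}
\item[(a)] For a single state $\nu'$ and a port $e$ other than its own, there is exactly one single state $\nu$ at $e$ with $\langle\alpha_\nu,\beta_{\nu'}\rangle=0$. It is at distance $2$ from $\nu'$, as one sees by sliding the points along the two disjoint arcs.
\item[(b)] There is exactly one double state with both points in a given port. It is adjacent to all single states at that port.
\end{enumerate}
We go through the taut transitions $(\nu,\nu')$.

\emph{Both states are single.} By (b) their ports differ, and by (a) we have $\langle\alpha_\nu,\beta_{\nu'}\rangle\neq0$. The amplitude is the square of this number times the second number in \eqref{eq:g1}.

\emph{The state $\nu$ is single and $\nu'$ is double.} Every neighbor of $\nu'$ is at distance at least $4$ from $\nu$. By (a) and (b), the two points of $\nu'$ lie in different ports, and these differ from the port of $\nu$. Let $\nu_1',\nu_2'$ be the neighbors of $\nu'$. The amplitude is $\langle\alpha_\nu,\beta_{\nu_1'}\rangle\langle\alpha_\nu,\beta_{\nu'_2}\rangle$ times the first number in \eqref{eq:g2}, and it is non-zero by (a). The case of a double $\nu$ and a single $\nu'$ is symmetric.

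\emph{Both states are double.} They have no common neighbor. Choose neighbors $\nu_1,\nu_2$ of $\nu$ whose arcs are disjoint and end at the two different points, and denote their ports by $e_1,e_2$. Choose $\nu_1',\nu_2'$, with ports $e_1',e_2'$, in the same way. The amplitude is the determinant of the matrix
\[
\bigl(\langle\alpha_{\nu_i},\beta_{\nu'_j}\rangle\,\psi_1^{e'_j}(u_1^{e_i})\bigr)_{i,j}.
\]
Suppose that $e_1=e_2$. By (b), this port differs from $e_1'$ and $e_2'$. On the plane spanned by the $\alpha_m$, the two functionals $\beta_{\nu'_j}$ kill arcs whose indices have different parities. So they are independent, and the determinant is non-zero. The case $e'_1=e'_2$ is symmetric.

Otherwise, since there are at most three ports, we may renumber so that $e_1=e_1'$. The determinant is then the product of the two off-diagonal entries, up to sign. If $\langle\alpha_{\nu_1},\beta_{\nu_2'}\rangle=0$, then $\nu_1=\nu_1'$, by the uniqueness in (a). The same holds if $\langle\alpha_{\nu_2},\beta_{\nu_1'}\rangle=0$. Both are excluded, so the amplitude is non-zero.
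\end{proof}

The next lemma uses the growth estimate in the reverse direction.

\begin{lemma}
\label{lem:refine}
Let $Q$ be a piece, with its ports prolonged to infinity. Suppose that $Q$ has a decomposition whose rays are the ports, whose other edges are rectangular, and all of whose pieces are good. Then $Q$ is good.
\end{lemma}

\begin{proof}
We include the auxiliary rectangle in $Q$, if there is one. Choose very general data on the new pieces, and glue them by \eqref{eq:glue}. This gives a $\K$--point of $\cR(Q)$. We show that the amplitude of a taut transition $(\nu,\nu')$ is non-zero at this point, for a suitable $\theta$.

For an integer $\ell>1$, consider the following braid. It brings the active points of $\nu$ in from distance $\ell$ to distance $1$, performs a fixed braid realizing the transition, and takes the active points of $\nu'$ out to distance $\ell$. An inactive point stays in the core of $Q$. Let $T_\ell$ be the induced map, and let $\gamma_\ell$ be a corresponding shortest path in the complex $Y$ of the given decomposition. Choose $\theta$ so as to avoid the countably many ratios which occur in these paths. Put $n(\nu)=1+\theta$ for a single state, and $n(\nu)=2$ for a double state.

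We have $T_\ell=D'_\ell T_1D_\ell$, with $D_\ell$ and $D'_\ell$ diagonal. If the amplitude were zero, the entry of $\bigwedge^2T_1$ paired with the leading entries of $\bigwedge^2D_\ell$ and $\bigwedge^2D'_\ell$ would vanish. With $c=\min(\theta,1-\theta)$, this would give
\begin{equation}
\label{eq:upper}
\deg{\textstyle\bigwedge^2}\,T_\ell\le (n(\nu)+n(\nu')-c)\,\ell+O(1).
\end{equation}

Now collapse all finite edges of the graph. This maps $Y$ to the Euclidean cone over $\Lambda(Q)$. It increases neither Euclidean lengths nor $\|\cdot\|$--lengths. The ends of $\gamma_\ell$ go to points on the rays $\nu$ and $\nu'$, at distances $R,R'\in\{\ell,\sqrt2\,\ell\}$ from the apex. The length of $\gamma_\ell$ is at most $R+R'+O(1)$, by comparison with our braid.

The angle between $\nu$ and $\nu'$ is at least $\pi$. So the image of $\gamma_\ell$ contains either the apex, or a point whose direction makes an angle of at least $\pi/2$ with both rays. If this point is at distance $\varrho$ from the apex, then
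\[
\sqrt{R^2+\varrho^2}+\sqrt{R'^2+\varrho^2}\le R+R'+O(1),
\]
whence $\varrho=O(\sqrt\ell)$. Thus $\gamma_\ell$ passes through a configuration in which both points are within $O(\sqrt\ell)$ of the core. It follows that its $\|\cdot\|$--length is at least $(n(\nu)+n(\nu'))\ell-O(\sqrt\ell)$. By Proposition \ref{prop:growth}, this contradicts \eqref{eq:upper} for large $\ell$.
\end{proof}

A compact surface with marked boundary intervals is a thickened graph with vertices of valence at most three. Lemmas \ref{lem:disc} and \ref{lem:refine} therefore give:
\begin{equation}
\label{eq:rect}
\textit{every piece whose ports are all rectangular is good.}
\end{equation}

We turn to circular ports. Say that a transition \emph{uses} a port $j$ times if $j$ of the active points of its two states lie in that port. By \emph{slitting} a circular port $c\times(0,\varepsilon)$ we mean removing $I\times(0,\varepsilon)$, for a small open interval $I\subset c$. This makes the port rectangular, and does not change the braid group. Let $Q^\flat\subset Q$ be obtained by slitting some ports. The inclusion induces a graph morphism $\Lambda(Q^\flat)\to\Lambda(Q)$, which is onto on vertices. Hence a taut transition of $Q$ comes from a taut transition of $Q^\flat$.

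\begin{lemma}
\label{lem:slit}
Let $Q$ be a piece which is not straight. Suppose that a transition uses each of the slit ports at most once. If its amplitude is not identically zero on $\cR(Q^\flat)$, then it is not identically zero on $\cR(Q)$.
\end{lemma}

\begin{proof}
It is enough to treat one port $e$, and we may assume that it is used once, say by the first state. For an eigenvector $u$, the class $\alpha\otimes u$ in the circular port is obtained from the corresponding class in the slit port by running outwards along the slit and adding a multiple of the outer circle. The added part is not moved by the braid, and it misses the cycles coming from the other ports. So the two amplitudes agree, up to a unit, when the basis at $e$ is an eigenbasis.

On $\cR(Q^\flat)$ the amplitude depends on the basis at $e$ only through $u^e_1$ or $u_1^e\wedge u_2^e$, and it does so linearly. Eigenvectors, and their wedge products, span the spaces in question. So the amplitude is non-zero for some ordering of an eigenbasis of some general $\cV$. This is a point of $\cR(Q)$. If the port is used by the second state, argue in the same way with the dual basis.
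\end{proof}

\begin{lemma}
\label{lem:annulus}
Let $Q$ be an annulus with a circular port $c$ at one boundary circle, and one port $e$ at the other. Assume either that $e$ is rectangular, or that $Q$ is straight. Then $Q$ is good.
\end{lemma}

\begin{proof}
If $e$ is rectangular and $c$ is used at most once, apply Lemma \ref{lem:slit} and \eqref{eq:rect}. If $Q$ contains only one point, then this point has a unique state at $c$, so a taut transition does not use $c$ twice. In a straight piece, a single point passing through contributes a unit. We may thus assume that both points lie in $Q$.

The eigenlines of the holonomy $M$ split $\cV$ on the whole annulus. Let $\lambda_i$ be the eigenvalue of $u_i^c$. Consider a taut transition between a single state at $c$ and a single state at $e$, in either order. Let $b(\lambda)$ be the intersection number of the corresponding arcs, with coefficients in $\chi$ twisted by the rank one system of holonomy $\lambda$. We claim that
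\begin{equation}
\label{eq:b}
b(\lambda)\not\equiv0 .
\end{equation}
Indeed, slit all circular ports, and allow independent bases at the two ports. The transition stays taut, and its amplitude becomes a $2\times2$ minor of $b(M)$, up to a unit. It is not identically zero, by \eqref{eq:rect}.

Next we list the taut transitions which remain. Every braid in $Q$ can be pushed into the port $c$. So there is a unique double state $p_c$ with both points in $c$, and it is adjacent to all single states at $c$. Call a double state \emph{mixed} if it has one point in each port. A mixed state is adjacent to a single state at each port, and every single state is adjacent to a mixed one. It follows that a taut transition which uses $c$ at least twice is of one of the first two types below. In the straight case, the symmetry between $c$ and $e$ leaves in addition only the third type.

\emph{The transition joins $p_c$ to a state with both points in $e$.} By symmetry, assume that it starts at $p_c$. The incoming plane is the whole of $H_1(Q\setminus P)$ with coefficients in the line $u_1^c$. Two disjoint arcs joining the points to the other boundary circle form a basis of its dual. The amplitude is thus a unit times $\psi^e_1(u_1^c)^2$.

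\emph{Both states $\nu,\nu'$ are mixed.} Denote their neighbors by $\nu_c,\nu_e$ and $\nu'_c,\nu'_e$. The matrix entry from $c$ to $c$ is zero, since $u^c_1$ and $u^c_r$ lie in different eigenlines. The amplitude is therefore
\[
\pm\,\psi_1^e(u_1^c)\,\psi_1^c(u_1^e)\,b(\lambda_1)\,b'(\lambda_r),
\]
where $b$ and $b'$ belong to the transitions $(\nu_c,\nu'_e)$ and $(\nu_e,\nu'_c)$. A single state at $e$ is adjacent to only one mixed state, because the windings of the other point can be absorbed in the port $c$. If $\nu_c$ were at distance $2$ from $\nu_e'$, it would therefore be adjacent to $\nu'$, contrary to tautness. So $(\nu_c,\nu_e')$ is taut, and likewise $(\nu_e,\nu'_c)$. Now use \eqref{eq:b}.

\emph{The piece is straight, and the states are single, at different ports.} Assume by symmetry that the first state is at $c$. The amplitude is $b(\lambda_1)b(\lambda_2)$, and \eqref{eq:b} applies again.
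\end{proof}

\begin{prop}
\label{prop:planar}
A planar piece with at least three boundary circles, each of them a circular port, is good.
\end{prop}

\begin{proof}
Fix a taut transition. Its two states have at most four active points altogether, so at most two ports are used more than once. Slit all the others. In the resulting piece $Q^\flat$, some boundary circle $c_0$ of the core is no longer a circular port.

For each remaining circular port, cut off a collar of the corresponding boundary circle by an arc with both ends on $c_0$. Choose these arcs disjoint from each other and from the ports, and thicken them to rectangular edges. What is left is a thickened graph with vertices of valence at most three. We obtain a decomposition of $Q^\flat$ whose pieces are those of Lemmas \ref{lem:disc} and \ref{lem:annulus}. By Lemma \ref{lem:refine}, $Q^\flat$ is good. Lemma \ref{lem:slit} completes the proof.
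\end{proof}

\section{Faithful representations and partial configuration spaces}
\label{sec:faithful}

Let $g\ge2$. Decompose $\Sigma_g$ into two planar cores $R_1,R_2$, joined by $g+1\geq3$ circular edges of length $1$. All pieces of this decomposition are good, by Lemma \ref{lem:annulus} and Proposition \ref{prop:planar}.

We need very general data on $R_1$ and $R_2$ which can be glued. Place $P$ in $R_1$. The gluing condition prescribes the boundary eigenvalues on $R_2$ in terms of those on $R_1$, up to a factor $\zeta^{\pm2}$ at one boundary circle. On each side, the eigenvalues lie in the torus on which their product is $1$. The condition is an isomorphism between the two tori, because $\zeta^{2r}=1$.

Each variety $\cR(R_i)$ dominates its torus. Indeed, at an irreducible tuple of matrices, the multiplication map on the product of their conjugacy classes is a submersion onto a fiber of the determinant. So the eigenvalues can be deformed freely, subject to the condition on their product. We may therefore choose very general matching eigenvalues, and then data above them which are very general in $\cR(R_1)$ and in $\cR(R_2)$. All taut transitions now have non-zero amplitude.

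Glue by \eqref{eq:glue}, with independent variables $z_1,z_2$ in place of $t,t^\theta$. This gives a local system $\cL$ over $\C(z_1,z_2)$. Transport it to a base configuration $P$ whose two points lie in the interiors of two different edges. Put $H=H_1(\Sigma_g\setminus P;\cL)$. Since $H_0$ and $H_2$ vanish, $\dim H=2gr$.

For $f\in G_k$, let $[f]\in H_1(\Sigma_g;\Z)$ be the sum of the classes of the two strands. Transport along $f$ tensors $\cL$ with the character $\gamma\mapsto\zeta^{\,\gamma\cdot[f]}$. Let $G_k^0$ be the finite index subgroup on which this character is trivial. For $f\in G_k^0$, the transported system is identified with $\cL$ by means of the stalk at a point off the strands. This identification is well-defined up to a power of $\zeta$. We obtain a homomorphism
\[
\rho\colon G_k^0\longrightarrow\GL(H)/\langle\zeta\rangle .
\]

\begin{prop}
\label{prop:faithful}
The homomorphism $\rho$ is injective.
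\end{prop}

\begin{proof}
The group $G_k$ acts on the complex $Y$. Let $y_0\in Y$ be the point defined by the base configuration, and suppose that $f\in G_k^0$ moves $y_0$. A shortest path from $y_0$ to $fy_0$ has finitely many segments, and at least one. Choose an irrational $\theta$ avoiding their ratios, and embed $\C(z_1,z_2)$ in $\K$ by $z_1=t$ and $z_2=t^\theta$. The identification of the transported system with $\cL$ preserves the complex bases, up to powers of $\zeta$. By Proposition \ref{prop:growth}, $\bigwedge^2\rho(f)$ has positive degree. So $\rho(f)\ne1$.

Hence $\ker\rho$ lies in the stabilizer of $y_0$. This stabilizer is generated by the two commuting loops which take one point around its leaf, and it maps injectively to $\pi_1(\Sigma_g)^2$. The image of $\ker\rho$ is thus an abelian normal subgroup of a finite index subgroup of $\pi_1(\Sigma_g)^2$. It is trivial, since $g\ge2$.
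\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
The field $\C(z_1,z_2)$ embeds in $\C$, and $\GL_{2gr}(\C)/\langle\zeta\rangle$ is a linear algebraic group. Linearity passes to finite index overgroups, by induction of representations. So $G_k$ is linear, by Proposition \ref{prop:faithful}. For $k=\infty$ we have $\zeta=-1$, we may take $r=4$, and $G^0_\infty$ has index $2^{2g}$.

The full braid group contains $P_2(\Sigma_g)$ with index $2$. In lower genus, $P_2(\Sigma_0)$ is trivial, and $P_2(\Sigma_1)$ is the product of $\Z^2$ with a free group of rank two. A connected surface with boundary embeds in a closed surface of genus at least two in such a way that no complementary component is a disc. Its braid group then embeds in that of the closed surface, by Paris--Rolfsen \cite{PR}. This proves Theorem \ref{thm:main1}.

Let $X$ be as in Theorem \ref{thm:main2}, with ramification index $k$. Its unramified part corresponds to a finite index subgroup of $P_2(\Sigma_g)$. The meridians of the ramification divisor are precisely the conjugates of $C^k$. Hence $\pi_1(X)$ is a subgroup of $G_k$.
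\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
For an edge $e=ij$, let $N_e\subset P(g,\G)$ be the normal closure of a meridian of the corresponding diagonal. These subgroups generate the kernel of $P(g,\G)\to\pi_1(\Sigma_g)^{\mathsf V}$.

Fix a base point $(z_i)$ with distinct coordinates. For a vertex $i$, let $S_i$ be the complement in $\Sigma_g$ of the points $z_j$ with $j$ adjacent to $i$. Let $U_i$ be the image of $\pi_1(S_i)$ in $P(g,\G)$. The full pure braid group maps onto $P(g,\G)$. Its Fadell--Neuwirth sequence shows that $U_i$ is normal, and that $N_{ij}$ is the image of the normal closure in $\pi_1(S_i)$ of a loop around $z_j$.

If $i\neq l$ are not adjacent, then $S_i\times S_l$ maps to $F(g,\G)$, so $U_i$ and $U_l$ commute. Since $\G$ has no triangle, any two distinct edges $e,e'$ have distinct non-adjacent vertices $i\in e$ and $l\in e'$. Thus $N_e$ and $N_{e'}$ commute.

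Let $p_e\colon P(g,\G)\to P_2(\Sigma_g)$ be induced by the projection given by $e$. It kills $N_{e'}$ for all $e'\ne e$. We claim that it is injective on $N_e$, where $e=ij$. Passing to the universal cover of $\Sigma_g$, we may write the kernel of $\pi_1(S_i)\to\pi_1(\Sigma_g)$ as a free product $A*B$. Here $A$ is free on loops around the lifts of $z_j$, and $B$ is free on loops around the other punctures. The image of $B$ commutes with $N_e$, so $N_e$ is the image of $A$. Moreover $A$ embeds in $\pi_1(\Sigma_g\setminus\{z_j\})$, which embeds in $P_2(\Sigma_g)$. This proves the claim.

It follows that $P(g,\G)\to\pi_1(\Sigma_g)^{\mathsf V}\times\prod_eP_2(\Sigma_g)$ is injective. The target is linear, by Theorem \ref{thm:main1}.
\end{proof}

\end{document}
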